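\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{fullpage}
\numberwithin{algorithm}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\lev}{\operatorname{lev}}

\begin{document}

\title{Dynamic Semi-Matchings with Almost Constant,\\ but Not Constant, Recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how often jobs must be reassigned to keep a \textit{semi-matching} nearly balanced while jobs arrive and depart, when each job has a bounded number of eligible machines. With two machines per job, this is the dynamic edge orientation problem of Brodal and Fagerberg [WADS 1999].

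For the upper bound, we show that a simple deterministic algorithm keeps the maximum load within a constant factor of the optimum with $2^{2^{2^{O(\log^* n)}}}$ amortized reassignments per update. This grows more slowly than $\log\log\cdots\log n$ for any fixed number of logarithms, and improves the $O(\log n)$ bound of Brodal and Fagerberg.

For the lower bound, we show that a constant number of reassignments is impossible. Any constant load requires $\Omega(2^{\log^* n})$ amortized reassignments, even for forests and even if all updates are known in advance. We also characterize when constant recourse is possible: exactly when the allowed load factor is at least some fixed iterated logarithm of $n$.
\end{abstract}

\section{Introduction}

A \textit{semi-matching} assigns every job to one of the machines that can process it. For a fixed set of unit jobs, the most balanced assignment can be computed quickly~\cite{HLLT06,FLN14}. In a running system, however, the set of jobs keeps changing, and moving a job is expensive. This paper asks how many moves it takes to stay balanced.

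Formally, there is a fixed set $V$ of machines and a set of jobs, initially empty. An \emph{update} either deletes a job or inserts one together with its nonempty list of \emph{eligible} machines. Every list has length at most $d$. We let $n$ be an upper bound on the number of machines plus the number of jobs present at any one time. After each update the algorithm must hold a semi-matching. The \emph{load} of a machine is the number of jobs assigned to it, and a \emph{move} is a change in the machine of a job. The \emph{recourse} is the total number of moves divided by the number of updates.

Exact balance is too much to ask. Take a path whose edges are jobs, and pin one more job alternately to its two ends. Keeping the load at one then moves every job each time. We therefore call an update sequence \emph{$L$-feasible} if a semi-matching of maximum load at most $L$ exists at all times, and we allow the algorithm a load $\Delta$ larger than $L$. The central question is whether $\Delta=O(L)$ is possible with constant recourse.

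Logarithms are binary. We write $\log^{(k)}$ and $\exp_k$ for the $k$-fold iterates of $x\mapsto\log x$ and $x\mapsto 2^x$. As usual, $\log^*n$ is the least $k$ with $\log^{(k)}n\le1$.

\paragraph{Related works}
The static problem was solved in $O(nm)$ time by Harvey, Ladner, Lov\'asz and Tamir~\cite{HLLT06} and in $O(\sqrt n\,m\log n)$ time by Fakcharoenphol, Laekhanukit and Nanongkai~\cite{FLN14}, where $m$ is the number of eligible pairs. Both papers give the dynamic setting as a motivation. Almost-linear time now follows from minimum-cost flow~\cite{CKL22}.

When jobs only arrive, Gupta, Kumar and Stein~\cite{GKS14} achieve a constant load factor with constant recourse. For an exact matching under arrivals, see the $\Omega(\log n)$ lower bound of Grove et al.~\cite{GKKV95}, the $O(\log^2n)$ upper bound of Bernstein, Holm and Rotenberg~\cite{BHR19}, and the recent discussion in~\cite{BBP26}. Classical load balancing algorithms that allow departures use logarithmic recourse~\cite{PW98,Wes00}.

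The case $d=2$ has a literature of its own. Here jobs are the edges of a graph on $V$, a semi-matching is an orientation, and load is out-degree. A graph of arboricity $L$ has an orientation of out-degree at most $L$. Brodal and Fagerberg~\cite{BF99} obtained out-degree $O(L)$ with recourse $O(\log n)$. They also showed that their algorithm competes with every offline strategy that has a somewhat smaller out-degree, so that the question is combinatorial. Kowalik~\cite{Kow07} obtained constant recourse with out-degree $O(L\log n)$. He, Tang and Zeh~\cite{HTZ14} interpolated between the two, making the load factor and the recourse both $O(\sqrt{\log n})$. Worst-case bounds appear in~\cite{KKPS14,BB17}. To our knowledge, these are the best published amortized trade-offs, and no lower bound has ruled out out-degree $O(L)$ with constant recourse.

\paragraph{Applications}
Short lists occur in replicated storage, where a request can be served only by the few disks that hold its data. Orientations of small out-degree are also a standard tool for dynamic sparse graphs. They give deterministic adjacency queries in linear space~\cite{BF99} and dynamic maximal matchings~\cite{NS16}. Our upper bound improves the update time of both (Corollary~\ref{cor:graphs}).

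\subsection*{Our results and techniques}
We answer the question in the negative, and show that the answer is very nearly positive. In the following summary, $d$ is a constant.

\begin{itemize}
\item \textbf{Upper Bound:} (Section~\ref{sec:upper})
Load $24dL$ can be maintained with recourse and amortized update time $\exp_3(O(\log^*n))$. This is $o(\log^{(k)}n)$ for every fixed $k$. Moreover, for every fixed $k$, load $O(L\log^{(k)}n)$ can be maintained with constant recourse. For $d=2$ the algorithm is that of Brodal and Fagerberg; the analysis is new. We show that machines which often pass a job around can agree on a common moment in its life, without knowing about each other. We then apply feasibility at those moments.

\item \textbf{Lower Bound:} (Section~\ref{sec:lower})
If $n\ge\exp_k(40\Delta^2)$, then load $\Delta$ requires recourse $(2^k-1)/4$, already for $d=2$ and $L=1$. For constant $\Delta$ this is $\Omega(2^{\log^*n})$. The bound holds for offline algorithms, and hence for randomized ones. We construct an operation on dynamic forests that doubles the recourse at the price of one exponentiation. Together with the upper bound, this characterizes the load factors that admit constant recourse (Corollary~\ref{cor:iff}).

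\item \textbf{Unknown and Uneven Loads:} (Section~\ref{sec:ext})
The bound $L$ is not needed. With the same recourse, every machine can be kept within a constant factor of its own load in the current optimal fractional solution, rounded up. In particular, the makespan and the total completion time are both within a constant factor of the current optimum.
\end{itemize}

Our two bounds on the recourse are both functions of $\log^*n$, but they do not match: one is singly and the other triply exponential. We also leave open the case of unbounded lists.

\section{Upper bound}\label{sec:upper}

In this section, we analyze Algorithm~\ref{alg:rotate}. Every job treats its list as a cycle. A job with only one eligible machine stays there during a flush, but we count this as a move too.

\begin{algorithm}
\caption{{\sc Rotate}$(\Delta)$, after an update}\label{alg:rotate}
\begin{algorithmic}[1]
\STATE Remove the deleted job, or put the inserted job on the first machine of its list.
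\WHILE{some machine $v$ holds more than $\Delta$ jobs}
\STATE \emph{Flush} $v$: move every job on $v$ to the next machine in its cycle.
\ENDWHILE
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:upper}
Fix $d$. On every $L$-feasible update sequence the following hold.
\begin{itemize}
\item[(a)] {\sc Rotate}$(24dL)$ has recourse $\exp_3(O(\log^*n))$.
\item[(b)] For every fixed $k$ there is a constant $C$ such that {\sc Rotate}$(\Delta)$ has recourse $O(1)$ whenever $\Delta\ge CL\log^{(k)}n$ and $n$ is large enough.
\end{itemize}
The same bounds hold for the amortized update time.
\end{theorem}

\subsection*{Overview}

\paragraph{Ticks and blocks}
We measure time in flushes and call a flush of $v$ a \emph{tick} of $v$. During any $d$ consecutive moves of a job, each of its machines ticks. Thus a job that moves often lives through many phases, in each of which all of its machines tick. This suggests the following abstraction.

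\begin{definition}
Let the times be $0,\dots,T-1$, and let each machine $v$ have a set $A_v$ of times, its ticks. An \emph{$r$-block} consists of a nonempty set of at most $d$ machines and an interval of times. The interval is divided into $r$ consecutive intervals, called \emph{phases}, and every phase contains a tick of every machine of the block.
\end{definition}

Define $T_0=T$ and $T_{i+1}=\lceil\log T_i\rceil+1$. This sequence is nonincreasing. By induction, $T_i\le\log^{(i)}T+3$ as long as $\log^{(i-1)}T\ge3$. It follows that $T_i\le3$ for $i\ge\log^*T+2$.

Given $d$ and an integer $k\ge1$, we use the parameters
\[
h=42d,\qquad w=6^kh,\qquad W=khw^{wh},\qquad K=4^W,\qquad r=K^{W+1}.
\]
Note that $r=\exp_3(O(k+\log d))$. Most of this section proves the following bound.

\begin{proposition}\label{prop:blocks}
Consider a collection of $B$ $r$-blocks. Suppose that, for every time $t$, the blocks containing $t$ can be assigned to machines of their own so that each machine gets at most $L$ of them. Then
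\[
rB\le\lambda L\sum_v|A_v|,\qquad\text{where }\lambda=4T_k\max(1,T_k/3)^w .
\]
In particular, $\lambda\le12$ if $T_k\le3$.
\end{proposition}

In words, the average tick accounts for only $O(L)$ phases of long-lived jobs. A flush moves more than $\Delta$ jobs, so most moves belong to jobs that move few times.

\paragraph{Our approach}
Each machine spreads a budget proportional to its number of ticks over the times, as prices. At each time a block collects the smallest price among its machines. By feasibility, the blocks together collect at most $L$ times the total budget. We must arrange that every block collects $\Omega(r)$.

There are two obstacles. First, the machines of a block tick at different times. In Section~\ref{sec:agree} we show that two interleaved sequences of $w$ times suffice to agree on a common time. Second, a machine may tick very often and very irregularly during a block, so it does not know which $w$ of its ticks to use. In Section~\ref{sec:choose} we prepare a family of $w$-tuples of ticks, of linear total weight, that serves all blocks at once.

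\subsection{Agreeing on a time}\label{sec:agree}

Call two nondecreasing sequences $z,z'$ of the same length \emph{interleaved} if $z_i\le z'_{i+1}$ and $z'_i\le z_{i+1}$ for all $i$. In that case, their numbers of entries below any given value differ by at most one. The same holds for entries above a value.

The next lemma adapts the recursion on common prefixes that was used to find interior points under differential privacy~\cite{BNS13,BNSV15}. It is also related to deterministic coin tossing~\cite{CV86}.

\begin{lemma}\label{lem:agree}
Let $k\ge0$ and $w=6^kh$. There is a random pair of maps $(f,\Lambda)$, defined on nondecreasing sequences $z$ of $w$ times, with the following properties.
\begin{itemize}
\item[(1)] $f(z)$ is a time in $[z_1,z_w]$, and $\Lambda(z)$ is a set of at most $T_k$ times.
\item[(2)] If $z$ and $z'$ are interleaved, then $\Pr[f(z)\notin\Lambda(z')]\le\frac2h\sum_{i=0}^{k-1}6^{-i}<\frac3h$.
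\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $k$, for all $T$ simultaneously. For $k=0$, let $f(z)=z_1$ and let $\Lambda(z)$ contain all times.

Let $k\ge1$ and $u=w/6$. A \emph{dyadic interval of level $\ell$} is a set of integers of the form $[a2^\ell,(a+1)2^\ell)$. For $i\le3u$, let $D_i(z)$ be the smallest dyadic interval that contains $z_i$ and $z_{w+1-i}$. These intervals shrink as $i$ grows, all contain $z_{3u}$, and have levels in $\{0,\dots,T_1-1\}$. Define the nondecreasing sequence
\[
y(z)=\bigl(\lev D_{2u}(z),\ \lev D_{2u-1}(z),\ \dots,\ \lev D_{u+1}(z)\bigr).
\]
If $z,z'$ are interleaved and $i<3u$, then $z'_i\le z_{i+1}\le z_{w-i}\le z'_{w+1-i}$. Hence $D_{i+1}(z)\subseteq D_i(z')$. By this and the symmetric inclusion, $y(z)$ and $y(z')$ are interleaved.

Draw $(f',\Lambda')$ for the parameters $k-1$ and $T_1$. Independently, draw $i$ uniformly from $\{1,\dots,u\}$. For a level $\ell$, let $D$ be the dyadic interval of level $\ell$ containing $z_{3u}$, and put
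\[
g_z(\ell)=
\begin{cases}
\min D&\text{if }z_i<\min D,\\
\max D&\text{otherwise, if }z_{w+1-i}>\max D,\\
\lfloor(\min D+\max D)/2\rfloor&\text{otherwise.}
\end{cases}
\]
Let $f(z)=g_z(f'(y(z)))$. Let $\Lambda(z)$ be the set of times of the form $g_z(\ell)$ with $\ell\in\Lambda'(y(z))$.

\medskip\noindent\textbf{(1)} The size bound is inherited from $\Lambda'$. For $\ell=f'(y(z))$ we have $D_{2u}(z)\subseteq D\subseteq D_i(z)$. In the first case of the definition, $f(z)\in[z_i,z_{3u}]$. In the second, $f(z)\in[z_{3u},z_{w+1-i}]$. In the third, $D=D_i(z)$. Then either $D$ is a single point, or $z_i$ and $z_{w+1-i}$ lie in different halves of $D$. Either way, $f(z)$ lies between them.

\medskip\noindent\textbf{(2)} Fix $(f',\Lambda')$ such that $\ell=f'(y(z))$ belongs to $\Lambda'(y(z'))$. Since $z'_{3u}\in D_{2u}(z)\subseteq D$, the values $g_z(\ell)$ and $g_{z'}(\ell)$ are computed from the same interval $D$. For each of the two tests, at most one value of $i$ gives different answers for $z$ and $z'$. Thus $g_z(\ell)\ne g_{z'}(\ell)$ with probability at most $2/u=2/(6^{k-1}h)$. Adding the failure probability of $(f',\Lambda')$ completes the proof.
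\end{proof}

\subsection{Choosing the ticks}\label{sec:choose}

Consider a block and one of its machines $v$. Number the ticks of $v$ as $1,2,\dots,|A_v|$ in time order, and call these numbers \emph{ranks}. There are integers $0\le\rho_0<\rho_1<\dots<\rho_r\le T$ such that phase $j$ contains the ranks in $(\rho_{j-1},\rho_j]$. We know nothing more about them.

We will look at the block through $w$ random zones of rapidly growing length. Draw $e$ uniformly from $\{0,\dots,wh-1\}$, and then draw $i$ uniformly from the multiples of $w^{e+1}$ in $[0,W)$. There are at least $kh$ choices for $i$. The \emph{pattern} is $s=(s_0,\dots,s_w)$, where
\[
s_a=K^{\,i+aw^e}.
\]
Thus $s_a\ge Ks_{a-1}$, and $Ks_w$ divides $r$. Independently, draw an \emph{offset} $x$ uniformly from $\{0,\dots,r-1\}$. For $1\le a\le w$, the \emph{zone} $Z_a$ consists of the phases in $(x+s_{a-1},x+s_a]$. A tuple of ranks $(t_1,\dots,t_w)$ \emph{fits} $(s,x)$ if $x+s_w\le r$ and each $t_a$ lies in a phase of $Z_a$.

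\begin{lemma}\label{lem:choose}
For every pattern $s$ there is a nonnegative weight function $\omega_s$ on increasing $w$-tuples of positive integers, not depending on the block or the machine, with the following properties.
\begin{itemize}
\item[(1)] For every $N$, the tuples with entries at most $N$ have total weight at most $2N\max(1,T_k/3)^w$.
\item[(2)] For every block and each of its machines, we can select a fitting tuple for all pairs $(s,x)$ outside a set of probability at most $18/h$. For each $s$, a tuple $\tau$ is selected for at most $\omega_s(\tau)$ offsets.
\end{itemize}
\end{lemma}

Families of tuples that meet all long chains of intervals were studied by Alon et al.~\cite{AKNSS08}. Our requirement is different, because the zones are prescribed and the weights matter. We first prove two claims about the zones.

\begin{claim}\label{cl:monotone}
Give each phase $j$ an arbitrary real value $\pi_j$. The probability that $x+s_w\le r$ and that the maxima of $\pi$ on $Z_1,\dots,Z_w$ form neither a nondecreasing nor a nonincreasing sequence is at most $1/h+2w/K$.
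\end{claim}

\begin{proof}
Put $\pi_j=-\infty$ for $j>r$. Call an interval $[c,c']$ of exponents \emph{flat} for $x$ if $\pi$ has the same maximum on $(x,x+K^c]$ as on $(x,x+K^{c'}]$. The pattern specifies a parent interval $[i,i+w^{e+1}]$ and its division into $w$ children of length $w^e$. All children of a flat parent are flat.

Fix $x$. Divide $[0,W]$ into intervals of length $w^e$, and let $\beta_e$ be the fraction of them that are flat. A $\beta_e-\beta_{e+1}$ fraction of them are flat but have a parent that is not. Hence at most a $w(\beta_e-\beta_{e+1})$ fraction of the parents are not flat but have a flat child. Averaged over the $wh$ values of $e$, this is at most $1/h$. If no child is flat, the maxima of the zones increase. It remains to treat a flat parent.

Now fix $s$, and call an offset flat if the parent is flat for it. Let $1\le a<w$, and suppose that there is a flat offset $x'$ in $[x+s_{a-1},x+s_a/2]$. Then $(x',x'+s_0]\subseteq Z_a$ and $Z_{a+1}\subseteq(x',x'+s_w]$. So the maximum on $Z_a$ is at least the maximum on $Z_{a+1}$.

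Call a flat offset $x$ \emph{$a$-bad} if no such $x'$ exists. Among any $s_a/2$ consecutive offsets, all the $a$-bad ones are at distance less than $s_{a-1}$ from the first $a$-bad one. Thus at most a $2s_{a-1}/s_a\le2/K$ fraction of the offsets are $a$-bad. Summing over $a$ proves the claim.
\end{proof}

For a power of two $b\le r$, divide the phases into $r/b$ consecutive \emph{$b$-groups}. The \emph{rate} of a $b$-group is the number of ranks in it divided by $b$. The \emph{frame} of $(s,x)$ is the $Ks_w$-group that contains phase $x+1$. We say that $(s,x)$ is \emph{proper} if its frame contains all of $(x,x+s_w]$. This fails with probability at most $1/K$.

\begin{claim}\label{cl:rate}
Fix $\theta>0$ and $1\le a\le w$. The probability that $(s,x)$ is proper, its frame has rate at least $\theta$, and $Z_a$ contains fewer than $\theta s_a/8$ ranks is at most $4/(kh)$.
\end{claim}

\begin{proof}
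Let the value of a group be $\min(1,\text{rate}/\theta)$, and let $\Phi(b)\in[0,1]$ be the average value of the $b$-groups. By concavity, the value of a group is at least the average value of its subgroups of any given size. In particular, $\Phi$ is nondecreasing.

The $(s_a/4)$-group containing phase $x+s_a/2$ lies inside $Z_a$. In the stated event, this group has value less than $1/2$, while the $Ks_w$-group containing it has value $1$. For fixed $s$, the fraction of phases for which this happens is at most
\[
2\bigl(\Phi(Ks_w)-\Phi(s_a/4)\bigr)\le2\bigl(\Phi(K^{i+w^{e+1}+1})-\Phi(K^i)\bigr).
\]
Fix $e$ and sum over $i$. Each difference $\Phi(K^{c+1})-\Phi(K^c)$ is covered at most twice, so the right-hand sides sum to at most $4$. There are at least $kh$ choices for $i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:choose}]
Since $W\ge kw^6$ and $W/\log W\ge\sqrt W\ge3w+1$, we have
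\begin{equation}\label{eq:big}
32(k+1)(9W^2)^w\le W^{3w+1}\le2^W=\sqrt K .
\end{equation}
Define thresholds $\theta_c=\sqrt K\,T_c^{\,w}$ for $0\le c\le k$, and $\theta_{k+1}=\sqrt K$. They are nonincreasing, and every rate is less than $\theta_0$. A frame is \emph{slow} if its rate is less than $\sqrt K$. Otherwise its rate lies in $[\theta_c,\theta_{c-1})$ for some $c\in\{1,\dots,k+1\}$, which we call its \emph{class}.

\paragraph{The weights}
For each class $c$, let $E_c=\lceil\log(r\theta_{c-1})\rceil$. Let $P_{c,a}$ be the largest power of two that is at most $\theta_cs_a/8$. We use the following families. If a tuple is in several of them, its weights are added.
\begin{itemize}
\item \emph{Shifted tuples} $(z+s_1,\dots,z+s_w)$, for integers $z\ge0$. Each has weight $1$.
\item \emph{Rising tuples of class $c$.} Here $t_1$ is a multiple of $P_{c,1}$. Each $t_{a+1}$ is the least multiple of $2^{\ell}$ above $t_a$, for some $\ell\in\{0,\dots,E_c\}$ that may depend on $a$. Each has weight $s_1$.
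\item \emph{Falling tuples of class $c$.} Here $t_w$ is a multiple of $P_{c,w}$. Each $t_a$ is the greatest multiple of $2^{\ell}$ below $t_{a+1}$, for some $\ell\in\{0,\dots,E_c\}$ that may depend on $a$. Each has weight $s_w$.
\end{itemize}

\noindent\textbf{(1)} The shifted tuples contribute at most $N$. For the others, note that
\[
E_c+1\le(2W^2+3W)+w(T_c-1)+1\le3W^2T_c
\]
and $P_{c,a}>\theta_cs_a/16$. So class $c$ contributes at most $32N(3W^2T_c)^w/\theta_c$. By~\eqref{eq:big}, this is at most $N/(k+1)$ for $c\le k$, and at most $N(T_k/3)^w/(k+1)$ for $c=k+1$. The bound follows by summation.

\medskip\noindent\textbf{(2)} We discard the pairs $(s,x)$ that are not proper, and consider two cases.

\medskip\noindent\textbf{Case 1: the frame is slow.} Fix $s$, $a$ and a slow frame with $b$ phases. Summed over the proper offsets with this frame, the differences $\rho_{x+s_{a-1}}-\rho_x$ total at most $s_{a-1}\sqrt K\,b$. Hence at most $b/\sqrt K$ of them are $s_a$ or more. We discard these offsets for every $a$, which costs probability at most $w/\sqrt K$ in total.

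Every phase contains a rank, so a remaining offset satisfies $\rho_{x+s_{a-1}}<\rho_x+s_a\le\rho_{x+s_a}$ for all $a$. Thus the shifted tuple with $z=\rho_x$ fits, and we select it. Different offsets get different tuples.

\medskip\noindent\textbf{Case 2: the frame has class $c$.} The \emph{height} of a positive integer is the exponent of the largest power of two dividing it. Every interval of positive integers has a unique element of maximum height, because between two integers of equal height there is a higher one. Let $t_a$ be the rank of maximum height in $Z_a$. This tuple fits, and we select it unless we discard the pair as follows.

Let $\pi_j$ be the maximum height in phase $j$, and discard the event of Claim~\ref{cl:monotone}. Also discard the events of Claim~\ref{cl:rate} for $\theta\in\{\theta_1,\dots,\theta_{k+1}\}$ and $a\in\{1,w\}$. The latter have total probability at most $8(k+1)/(kh)\le16/h$.

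Suppose that the heights of $t_1,\dots,t_w$ are nondecreasing. We check that the tuple is rising of class $c$. The zone $Z_1$ contains at least $P_{c,1}$ consecutive ranks, so $P_{c,1}$ divides $t_1$. Let $\ell$ be the height of $t_{a+1}$. All integers strictly between $t_a$ and $t_{a+1}$ have height less than $\ell$, so $t_{a+1}$ is the least multiple of $2^\ell$ above $t_a$. If $\ell>E_c$, we may replace $\ell$ by $E_c$, because the frame has at most $2^{E_c}$ ranks. Finally, a given rank lies in $Z_1$ for at most $s_1$ offsets, so the weight $s_1$ suffices.

If the heights are nonincreasing, the symmetric argument shows that the tuple is falling of class $c$. A given rank lies in $Z_w$ for at most $s_w$ offsets, so again the weight suffices.

\medskip
By~\eqref{eq:big}, the total probability discarded is at most
\[
\frac1K+\frac w{\sqrt K}+\frac1h+\frac{2w}K+\frac{16}h\le\frac{17}h+\frac{3w+1}{\sqrt K}\le\frac{18}h .\qedhere
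\]
\end{proof}

\subsection{Counting the blocks}

\begin{proof}[Proof of Proposition~\ref{prop:blocks}]
Draw a pattern $s$ and, independently, the maps $(f,\Lambda)$ of Lemma~\ref{lem:agree}. For a tuple $\tau$ of ranks of $v$, let $A_v[\tau]$ be the corresponding sequence of times. Define the \emph{price} of $v$ at time $t$ by
\[
p_v(t)=\sum_{\tau\,:\ t\in\Lambda(A_v[\tau])}\omega_s(\tau).
\]
By part (1) of the two lemmas, $\sum_tp_v(t)\le(\lambda/2)|A_v|$.

Consider a block. For an offset $x$ with $x+s_w\le r$, let $z(x)$ be the sequence of the last times of the zones $Z_1,\dots,Z_w$. Call $x$ \emph{successful} if, for every machine $v$ of the block, Lemma~\ref{lem:choose} selects a tuple $\tau$ for $(s,x)$ and $f(z(x))\in\Lambda(A_v[\tau])$. If $\tau$ fits, then $A_v[\tau]$ and $z(x)$ are interleaved. Hence a random offset fails with probability at most $d(18+3)/h=1/2$. The expected number of successful offsets is therefore at least $r/2$.

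Each time $f(z(x))$ lies in the block. Fix such a time $t$ and a machine $v$ of the block. A tuple $\tau$ is selected for at most $\omega_s(\tau)$ offsets, so at most $p_v(t)$ successful offsets have $f(z(x))=t$.

At each time $t$, apply this bound with the machine to which the block is assigned at that time. Each machine is used for at most $L$ blocks. Thus the number of successful offsets, over all blocks, is always at most
\[
L\sum_t\sum_vp_v(t)\le\frac{\lambda L}2\sum_v|A_v| .
\]
Its expectation is at least $rB/2$, which proves the proposition.
\end{proof}

\subsection{Recourse and running time}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $k\ge1$ be arbitrary for now. Put $T=4drn+1$, let $\lambda$ be as in Proposition~\ref{prop:blocks}, and suppose that $\Delta\ge2d\lambda L$.

Consider $\phi\le T$ consecutive flushes, numbered from $0$. Suppose that they make $\mu$ moves and involve $J$ jobs. Let $A_v$ be the set of flushes of $v$. Then $\sum_v|A_v|=\phi\le\mu/\Delta$.

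For each job, start a phase at its first move, and end a phase after every $d$-th move, starting the next one immediately. Every completed phase contains a tick of every eligible machine. Group the completed phases into consecutive $r$-blocks, leaving out fewer than $dr$ moves of the job. Blocks that contain a given time belong to distinct jobs, all present at that time. Hence Proposition~\ref{prop:blocks} applies, and
\[
\mu\le dr(B+J)\le d\lambda L\,\frac\mu\Delta+drJ\le\frac\mu2+drJ .
\]
Thus $\mu\le2drJ$.

Divide the updates into epochs of $n$ updates. An epoch involves at most $2n$ jobs. If it had $T$ or more flushes, then its first $T$ flushes would give $T\le\mu\le4drn$, a contradiction. So the algorithm terminates, and each epoch has at most $4drn$ moves. In the first epoch, $J$ is also at most the number of updates made. Therefore the recourse is at most $6dr$.

For (a), note that $\log^*T\le\max(\log^*n,\log^*k)+O(1)$. We may therefore choose $k=\log^*n+O(1)$ so that $T_k\le3$. Then $\lambda\le12$ and $r=\exp_3(O(\log^*n))$.

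For (b), use $k+1$ in place of $k$. Then $r$ and $w$ are constants, and
$\lambda=O\bigl((\log^{(k+1)}n)^{w+1}\bigr)=O(\log^{(k)}n)$.

Finally, keep a linked list of jobs for each machine and a list of overloaded machines. Then every update and every move takes constant time.
\end{proof}

\begin{corollary}\label{cor:graphs}
Consider an initially empty $n$-vertex graph whose arboricity stays at most a given $L$ under edge insertions and deletions. Deterministically, in linear space and $O(L)+\exp_3(O(\log^*n))$ amortized time per update, we can maintain an orientation of out-degree at most $48L$ and a maximal matching, and answer adjacency queries in $O(L)$ worst-case time.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:upper}(a) with $d=2$. As in~\cite{BF99}, an edge is found by scanning the out-edges of its ends. For the matching we use the reduction of Neiman and Solomon~\cite{NS16}. Every vertex keeps a list of its unmatched in-neighbors, which costs $O(1)$ per move. A vertex can then find an unmatched neighbor, or announce a change in its own status, in $O(L)$ time. An update needs $O(1)$ such operations.
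\end{proof}

For comparison, the bound of~\cite{HTZ14} for maximal matching is $O(L+\sqrt{L\log n})$.

\section{Lower bound}\label{sec:lower}

In this section, machines are vertices, jobs are edges, and the edges present always form a forest. Such a sequence is $1$-feasible: root every tree and assign each edge to its lower end.

\begin{theorem}\label{thm:lower}
Let $\Delta,k\ge1$ be integers and let $n\ge\exp_k(40\Delta^2)$. There is a sequence of updates to a forest on which every sequence of semi-matchings of maximum load at most $\Delta$ has recourse at least $(2^k-1)/4$.
\end{theorem}

The sequence ends with the empty forest, so it can be repeated to any length.

\subsection*{Overview}
We insert and delete every edge of a $4\Delta$-regular graph once. At certain moments, called marks, all edges at a vertex are present, and so most of them are assigned to their other ends. If both ends of every edge are marked again and again during its life, most edges must move back and forth.

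The difficulty is to keep edges alive that long without closing a cycle. Given one such schedule, we run many copies of it. Whenever it wants to delete an edge, we divide the copies into two halves so that the ends of that edge fall into different halves. We then continue with one half at a time and keep the edge. Running the schedule backwards on the way out of the recursion doubles the number of marks.

The graph we use is a standard $\mathbb Z_2^m$-cover. The idea of turning time into depth in a tree also appears in the privacy lower bound of Bun et al.~\cite{BNSV15}.

\subsection{Marked schedules}

\begin{definition}
Let $H$ be a simple graph without isolated vertices. A \emph{schedule of order $q$} on $H$ is a sequence of edge insertions, edge deletions and vertex \emph{marks} with the following properties.
\begin{itemize}
\item[(1)] Every edge is inserted once and later deleted once. Every vertex is marked $q$ times.
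\item[(2)] For every edge $uv$, all marks of $u$ and $v$ occur while $uv$ is present. In time order, they form $q$ consecutive pairs, each with one mark of $u$ and one of $v$.
\item[(3)] The edges present always form a forest.
\end{itemize}
\end{definition}

Marks are not updates. They only name moments at which we inspect the assignment.

\begin{lemma}\label{lem:marks}
On a schedule of order $q$ on a $4\Delta$-regular graph, keeping the load at most $\Delta$ requires recourse at least $q/4$.
\end{lemma}

\begin{proof}
Let the graph be $(V,E)$. Consider an edge $uv$ and one of its $q$ pairs. If the edge is assigned to $u$ at the mark of $u$, or to $v$ at the mark of $v$, charge the pair to that mark. Otherwise the edge moves between the two marks. Each mark is charged at most $\Delta$ times. So there are at least $q|E|-\Delta q|V|=q|E|/2$ moves, against $2|E|$ updates.
\end{proof}

\subsection{Doubling the order}

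\begin{lemma}\label{lem:double}
If a regular graph with $m$ edges has a schedule of order $q$, then some regular graph of the same degree with $m2^m$ edges has a schedule of order $2q+1$.
\end{lemma}

\begin{proof}
Let $H$ be the given graph, and number its edges $e_1,\dots,e_m$ in order of deletion. The schedule has the form
\[
\sigma_1,\ \text{delete }e_1,\ \sigma_2,\ \text{delete }e_2,\ \dots,\ \sigma_m,\ \text{delete }e_m,
\]
where each $\sigma_j$ consists of insertions and marks. Let $F_j$ be the forest present just before $e_j$ is deleted. It consists of the edges $e_i$ with $i\ge j$ that are inserted in $\sigma_1,\dots,\sigma_j$.

The new graph $\tilde H$ has the vertices $(v,y)$, where $v$ is a vertex of $H$ and $y\in\{0,1\}^m$. For $e_i=uv$ and every $y$, it has an edge joining $(u,y)$ to $(v,y')$, where $y'$ is $y$ with bit $i$ flipped. We call this edge a \emph{copy} of $e_i$. The vertex $(v,y)$ meets exactly one copy of each edge at $v$, so the degree is unchanged. The new schedule is produced by calling Algorithm~\ref{alg:visit} on the empty string.

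\begin{algorithm}
\caption{{\sc Visit}$(p)$, where $p$ is a string of at most $m$ bits}\label{alg:visit}
\begin{algorithmic}[1]
\IF{$|p|=m$}
\STATE Mark $(v,p)$ for every vertex $v$ of $H$, and return.
\ENDIF
\STATE Let $j=|p|+1$, and let $Q$ be the set of vertices $(v,y)$ such that $y$ begins with $p$.
\STATE\label{line:down} Go through $\sigma_j$. For an insertion of $e$, insert all copies of $e$ inside $Q$. For a mark of $v$, mark all $(v,y)\in Q$.
\STATE\label{line:rec} Call {\sc Visit}$(p0)$ and then {\sc Visit}$(p1)$.
\STATE\label{line:up} Repeat the events of line~\ref{line:down} in reverse order, with deletions in place of insertions.
\end{algorithmic}
\end{algorithm}

We verify the three properties of a schedule.

\medskip\noindent\textbf{(1)} If $e_i$ is inserted in $\sigma_b$, then $b\le i$. So the ends of a copy of $e_i$ agree in their first $b-1$ bits. The copy is inserted and deleted by the call on these bits, and by no other call. A vertex $(v,y)$ gets $q$ marks in line~\ref{line:down}, one in the call on $y$, and $q$ in line~\ref{line:up}.

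\medskip\noindent\textbf{(2)} Take a copy of $e_i=uv$ with ends $(u,y)$ and $(v,y')$. In the old schedule, all marks of $u$ and $v$ occur in $\sigma_1,\dots,\sigma_i$, after the insertion of $e_i$. The calls that replay $\sigma_1,\dots,\sigma_i$ are the same for $y$ and $y'$.

Hence the copy is inserted first, and then its ends get $q$ pairs of marks in the old order. Next, the calls on $y$ and $y'$ give one more pair. Both take place within line~\ref{line:rec} of the call on the first $i-1$ bits. Then the first $q$ pairs are repeated in reverse, and finally the copy is deleted.

\medskip\noindent\textbf{(3)} Every call deletes what it inserted. So the edges present at any moment are among those present during the call on some $z\in\{0,1\}^m$. Fix $z$, and suppose that the latter edges contain a cycle $C$. Let $j$ be the first position in which some vertex of $C$ differs from $z$. It exists because every edge flips a bit. Call a vertex of $C$ \emph{outer} if its bit $j$ differs from $z_j$.

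We claim that every edge of $C$ with an outer end is a copy of an edge of $F_j$. Let it be a copy of $e_i$, where $e_i$ is inserted in $\sigma_b$. Both of its ends agree with $z$ before position $j$, so $i\ge j$. Since it is present, both ends agree with $z$ in the first $b-1$ positions, so $b\le j$. This proves the claim.

Map $C$ to a walk in $H$ by forgetting the bit strings. Consecutive edges of $C$ are copies of different edges, so this walk never backtracks. A walk in a forest that never backtracks is a path. If all vertices of $C$ are outer, we obtain a closed such walk in $F_j$, which is impossible. Otherwise, take a maximal arc of outer vertices on $C$, together with the edge entering it and the edge leaving it. These two edges flip bit $j$, so both are copies of $e_j$. We obtain a path in $F_j$ that uses $e_j$ twice, which is again impossible.
\end{proof}

\subsection{Size of the construction}

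\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Start from the complete graph on $4\Delta+1$ vertices. Inserting and deleting its edges one at a time gives a schedule of order $0$. Applying Lemma~\ref{lem:double} $k$ times gives order $2^k-1$, and Lemma~\ref{lem:marks} gives the recourse.

Let $m_i$ be the number of edges after $i$ steps. Then $4m_0\le40\Delta^2$ and $4m_{i+1}=4m_i2^{m_i}\le2^{4m_i}$. Hence $m_k\le\exp_k(40\Delta^2)\le n$. There are $m_k/(2\Delta)$ machines, and fewer jobs than machines at any time, so their total number is at most $n$.
\end{proof}

For constant $\Delta$ we may take $k=\log^*n-O(1)$, which gives recourse $\Omega(2^{\log^*n})$. We also obtain the promised characterization.

\begin{corollary}\label{cor:iff}
Fix $d\ge2$. Load $\Delta(n)$ can be maintained with constant recourse on all $1$-feasible sequences if and only if there is a $k$ such that $\Delta(n)\ge\log^{(k)}n$ for all large $n$. This holds for both online and offline algorithms.
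\end{corollary}

\begin{proof}
If such a $k$ exists, apply Theorem~\ref{thm:upper}(b) with $k+1$. Conversely, suppose that the recourse is at most $c$, and choose $k$ with $(2^k-1)/4>c$. By Theorem~\ref{thm:lower}, $40\Delta(n)^2>\log^{(k)}n$. Thus $\Delta(n)\ge\log^{(k+1)}n$ for all large $n$.
\end{proof}

\section{Extension to unknown and uneven loads}\label{sec:ext}

So far we have compared all machines, at all times, with a single number $L$. We now compare each machine with its own current share of the work.

A \emph{balanced} assignment splits every job fractionally among its eligible machines so as to minimize $\sum_v\alpha_v^2$, where $\alpha_v$ is the fractional load of $v$. This is the balanced flow of Bernstein, Holm and Rotenberg~\cite{BHR19}. The loads are unique by strict convexity. Let $q_j$ be the smallest load among the eligible machines of job $j$. By optimality, $j$ is placed only on machines of load exactly $q_j$. In particular, $q_j>0$.

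\begin{theorem}\label{thm:ext}
Fix $d$. There is a deterministic polynomial-time online algorithm with recourse $\exp_3(O(\log^*n))$ that keeps the load of every machine $v$ at most $384d\max(1,\alpha_v)$, where $\alpha$ refers to the current jobs.
\end{theorem}

We need to know that the values $q_j$ change slowly. The monotonicity in the next lemma is from~\cite{BHR19}; we include its short proof.

\begin{lemma}\label{lem:slow}
Let $q$ and $q'$ be the values before and after an update. Then $\sum_j|\ln q'_j-\ln q_j|\le1$, where the sum is over the jobs present both before and after it.
\end{lemma}

\begin{proof}
By symmetry, assume that the update is an insertion. Let $S=\{v:\alpha'_v<\alpha_v\}$. Suppose that job $j$ was partly on a machine $v\in S$. For every eligible $u\notin S$ we have $q'_j\le\alpha'_v<\alpha_v=q_j\le\alpha_u\le\alpha'_u$. So $j$ is now entirely on $S$. Hence the total load of $S$ has not decreased, and $S$ must be empty. It follows that $q'_j\ge q_j$ for all old jobs.

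Let $J$ be the number of old jobs, and let $x_{jv}$ be their old fractions. Then
\[
\sum_j\frac{q'_j}{q_j}\le\sum_j\ \sum_{v:\,x_{jv}>0}x_{jv}\frac{\alpha'_v}{\alpha_v}\le\sum_v\alpha'_v=J+1 .
\]
The lemma follows from $\ln t\le t-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
After each update, compute the values $\hat q_j=\max(1,q_j)$. We keep the jobs in layers $i=0,1,\dots$. A new job is placed in the layer with $2^i\le\hat q_j<2^{i+1}$. It stays there while $2^{i-1}\le\hat q_j<2^{i+2}$, and is otherwise placed afresh by the same rule. In each update we perform all removals from layers before any insertions into layers.

The balanced assignment puts the jobs of layer $i$ only on machines of load less than $2^{i+2}$. By the integrality of flows, the update sequence of layer $i$ is $2^{i+2}$-feasible. We run a separate copy of {\sc Rotate}$(24d\cdot2^{i+2})$ on it. A machine $v$ is eligible for a job of layer $i$ only if $2^{i-1}\le\max(1,\alpha_v)$. Summing a geometric series gives the bound on its load.

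Between two placements of a job, $\hat q_j$ changes by a factor of at least two. By Lemma~\ref{lem:slow}, there are at most $1/\ln2$ changes of layer per update, amortized. So the layers together receive $O(1)$ amortized updates per original update, and Theorem~\ref{thm:upper}(a) bounds the recourse.
\end{proof}

We close by translating the theorem into the usual objectives. Let $\ell_v$ be the loads of the algorithm, let $J\ge1$ be the number of jobs, and put $C=384d$.

\paragraph{Makespan}
A job placed on a machine of largest $\alpha_v$ has only such machines in its list. Hence the optimal makespan is at least $\max(1,\max_v\alpha_v)$, and ours is within a factor $C$ of it.

\paragraph{Total completion time}
This is the cost $\sum_v\ell_v(\ell_v+1)/2$ studied in~\cite{HLLT06,FLN14}. The optimum is at least $(J+\sum_v\alpha_v^2)/2$. Treating the machines with $\alpha_v\le1$ and with $\alpha_v>1$ separately, our cost is at most $\sum_v\ell_v^2\le CJ+C^2\sum_v\alpha_v^2$. It is therefore within a factor $2C^2$ of the optimum.

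\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{AKNSS08}
N.~Alon, H.~Kaplan, G.~Nivasch, M.~Sharir, and S.~Smorodinsky.
Weak $\varepsilon$-nets and interval chains.
\emph{J. ACM}, 55(6), 2008.

\bibitem{BBP26}
J.~Balig\'acs, B.~Bosek, P.~Putra, M.~Soko{\l}owski, and A.~Zych-Pawlewicz.
A tight lower bound for malicious online bipartite matching with limited recourse budget.
arXiv:2608.22524, 2026.

\bibitem{BNS13}
A.~Beimel, K.~Nissim, and U.~Stemmer.
Private learning and sanitization: Pure vs.\ approximate differential privacy.
In \emph{APPROX-RANDOM}, 2013.

\bibitem{BB17}
E.~Berglin and G.~S. Brodal.
A simple greedy algorithm for dynamic graph orientation.
In \emph{ISAAC}, 2017.

\bibitem{BHR19}
A.~Bernstein, J.~Holm, and E.~Rotenberg.
Online bipartite matching with amortized $O(\log^2n)$ replacements.
\emph{J. ACM}, 66(5), 2019. arXiv:1707.06063.

\bibitem{BF99}
G.~S. Brodal and R.~Fagerberg.
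Dynamic representations of sparse graphs.
In \emph{WADS}, 1999.

\bibitem{BNSV15}
M.~Bun, K.~Nissim, U.~Stemmer, and S.~Vadhan.
Differentially private release and learning of threshold functions.
In \emph{FOCS}, 2015.

\bibitem{CKL22}
L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva.
Maximum flow and minimum-cost flow in almost-linear time.
In \emph{FOCS}, 2022.

\bibitem{CV86}
R.~Cole and U.~Vishkin.
Deterministic coin tossing with applications to optimal parallel list ranking.
\emph{Information and Control}, 70(1), 1986.

\bibitem{FLN14}
J.~Fakcharoenphol, B.~Laekhanukit, and D.~Nanongkai.
Faster algorithms for semi-matching problems.
\emph{ACM Trans. Algorithms}, 10(3), 2014. arXiv:1004.3363.

\bibitem{GKKV95}
E.~F. Grove, M.-Y. Kao, P.~Krishnan, and J.~S. Vitter.
Online perfect matching and mobile computing.
In \emph{WADS}, 1995.

\bibitem{GKS14}
A.~Gupta, A.~Kumar, and C.~Stein.
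Maintaining assignments online: Matching, scheduling, and flows.
In \emph{SODA}, 2014.

\bibitem{HLLT06}
N.~J.~A. Harvey, R.~E. Ladner, L.~Lov\'asz, and T.~Tamir.
Semi-matchings for bipartite graphs and load balancing.
\emph{J. Algorithms}, 59(1), 2006.

\bibitem{HTZ14}
M.~He, G.~Tang, and N.~Zeh.
Orienting dynamic graphs, with applications to maximal matchings and adjacency queries.
In \emph{ISAAC}, 2014.

\bibitem{KKPS14}
T.~Kopelowitz, R.~Krauthgamer, E.~Porat, and S.~Solomon.
Orienting fully dynamic graphs with worst-case time bounds.
In \emph{ICALP}, 2014.

\bibitem{Kow07}
{\L}.~Kowalik.
Adjacency queries in dynamic sparse graphs.
\emph{Inf. Process. Lett.}, 102(5), 2007.

\bibitem{NS16}
O.~Neiman and S.~Solomon.
Simple deterministic algorithms for fully dynamic maximal matching.
\emph{ACM Trans. Algorithms}, 12(1), 2016.

\bibitem{PW98}
S.~Phillips and J.~Westbrook.
On-line load balancing and network flow.
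\emph{Algorithmica}, 21(3), 1998.

\bibitem{Wes00}
J.~Westbrook.
Load balancing for response time.
\emph{J. Algorithms}, 35(1), 2000.

\end{thebibliography}

\end{document}
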